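\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,fullpage,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title{Two-sided annealed heat kernel estimates for random walks on critical percolation clusters in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove matching upper and lower bounds, valid at all times and all points, for the annealed transition probabilities of the simple random walk on critical bond percolation clusters in $\Zd$, $d\geq 11$. On the incipient infinite cluster, the probability of being at $x$ at time $n$ is of order $n^{-2/3}|x|^{4-d}\exp\{-c(|x|^6/n)^{1/5}\}$, with different constants $c$ in the two bounds. When the cluster is not conditioned, the prefactor becomes $|x|^{-d-2}$. It follows that the Alexander-Orbach conjecture holds in expectation up to constants, and that the mean square displacement is of order $n^{1/3}$ on the incipient infinite cluster and of order $\log n$ without conditioning. The main step is a finite-size criterion for the killed random walk, which turns estimates holding with high probability at one scale into exponential bounds.
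\end{abstract}

\section{Introduction}

The subject of this article is the simple random walk on a critical percolation cluster, de Gennes' ``ant in the labyrinth'' \cite{dG}. We first fix notation. Let $\bP$ be the law of nearest-neighbour bond percolation $\omega$ on $\Zd$ at the critical parameter $p_c$. Write $|x|$ and $|x|_1$ for the $\ell^\infty$ and $\ell^1$ norms, and set $\jp{x}:=\max\{|x|,1\}$. We assume throughout that $d>6$ and that
\begin{equation}\label{T}
\tau(x):=\bP(0\lra x)\asymp\jp{x}^{2-d},\hspace{20pt}\forall x\in\Zd.
\end{equation}
This is known for every $d\geq 11$ (\cite{Hara}, \cite{FH}), and is expected for every $d>6$. Here $f\lesssim g$ means $f\leq Cg$, and $f\asymp g$ means $f\lesssim g\lesssim f$. The letters $c,C$ denote constants in $(0,\infty)$ that may change from line to line, and depend only on $d$ and on constants already fixed.

The cluster of the origin is $\bP$-a.s.\ finite. The law $\bP_\infty$ of the incipient infinite cluster is the weak limit of $\bP(\cdot\,|\,0\lra w)$ as $|w|\rightarrow\infty$; see \cite{HJ} and \cite{CCHS}. We will not need the existence of this limit, since our arguments apply to any subsequential limit.

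Given $\omega$, let $X=((X_n)_{n\geq0},P^\omega_y)$ be the discrete time simple random walk on the open edges, which stays put if started at an isolated vertex. We write $d_\omega$ for the graph distance of $\omega$, $T_y$ for the hitting time of $y$, and $p_n(y,z):=P^\omega_y(X_n=z)/\deg_\omega(z)$ for the transition density. The two annealed laws we consider are
\[\mathbb{P}:=\int P^\omega_0(\cdot)\,d\bP,\hspace{30pt}\mathbb{P}_\infty:=\int P^\omega_0(\cdot)\,d\bP_\infty.\]

For supercritical percolation, Barlow \cite{Barlow} proved two-sided Gaussian heat kernel bounds. At criticality the walk is subdiffusive \cite{Kesten}, and detailed estimates were first obtained on Galton-Watson trees conditioned to survive, which serve as a model for the incipient infinite cluster. For binomial offspring, Barlow and Kumagai \cite{BK} gave two-sided annealed bounds both on and off the diagonal. For offspring distributions attracted to a stable law, Croydon and Kumagai \cite{CK} identified the spectral dimension. They also bounded fractional moments of the transition density along the backbone, from above everywhere and from below near the diagonal. They left open the first moments of the transition density and the displacement, as well as the off-diagonal lower bound, the difficulty being that they could control bad parts of the tree only with polynomial tails.

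The same difficulty is present on the lattice. Building on the work of Barlow, J\'arai, Kumagai and Slade \cite{BJKS} on oriented percolation, Kozma and Nachmias \cite{KN09} proved the Alexander-Orbach conjecture \cite{AO} in high dimensions, in the form $p_{2n}(0,0)=n^{-2/3+o(1)}$, $\bP_\infty$-a.s. The Euclidean scale $n^{1/6}$ of the walk was identified in \cite{HHH}. Scaling limits are studied in \cite{BCF} and \cite{SL}, and the slightly supercritical regime in \cite{GHL}. These results concern typical behaviour. To our knowledge, no sharp off-diagonal estimate has been available for critical percolation on $\Zd$, and our main result provides one. Set
\[\Phi(x,n):=\left(\frac{|x|^6}{n}\right)^{1/5},\]
and call $(x,n)\in\Zd\times\mathbb{N}$ \emph{admissible} if $n-|x|_1$ is even and non-negative. Unless the origin is isolated, $X_n=x$ is impossible for any other pair.

\begin{thm}\label{iic} There exist constants $c_1,\dots,c_4\in(0,\infty)$ such that, for every admissible $(x,n)$,
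\[c_1n^{-2/3}\jp{x}^{4-d}e^{-c_2\Phi(x,n)}\leq\mathbb{P}_\infty(X_n=x)\leq c_3n^{-2/3}\jp{x}^{4-d}e^{-c_4\Phi(x,n)}.\]
\end{thm}

In de Gennes' original formulation, the ant is dropped on an arbitrary site, with no conditioning of its cluster. Finite clusters of diameter comparable to $|x|$ then dominate, and the prefactor no longer depends on time.

\begin{thm}\label{free} There exist constants $c_1,\dots,c_4\in(0,\infty)$ such that, for every admissible $(x,n)$,
\[c_1\jp{x}^{-d-2}e^{-c_2\Phi(x,n)}\leq\mathbb{P}(X_n=x)\leq c_3\jp{x}^{-d-2}e^{-c_4\Phi(x,n)}.\]
\end{thm}

The form of $\Phi$ comes from a competition between the cluster and the walk. An open path of length $\ell$ reaches $x$ at a cost of $\exp\{-c|x|^2/\ell\}$, and the walk travels an intrinsic distance $\ell$ in time $n$ at a cost of $\exp\{-c(\ell^3/n)^{1/2}\}$. Optimising over $\ell$ gives $\Phi$. The importance of atypical environments for annealed off-diagonal bounds was shown for the planar uniform spanning tree in \cite{BCK}, and this kind of optimisation was carried out for the walk on a high-dimensional loop-erased random walk in \cite{CSW}.

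Both theorems are strong enough to give moments of every order.

\begin{cor}\label{mom} For each $q>0$ and all $n\geq2$,
\[\bE_\infty\left(p_{2n}(0,0)\right)\asymp n^{-2/3},\hspace{20pt}\mathbb{E}_\infty\left(|X_n|^q\right)\asymp n^{q/6},\hspace{20pt}\mathbb{E}_\infty\left(d_\omega(0,X_n)^q\right)\asymp n^{q/3},\]
with constants that may depend on $q$. Moreover, $\mathbb{E}(|X_n|^2)\asymp\log n$.
\end{cor}

The first and third estimates answer, for the incipient infinite cluster itself, the first moment questions on the transition density and displacement that were raised for trees in \cite{CK}. The last estimate sharpens the scaling prediction of \cite{GAA}, according to which the exponent of the mean square displacement, averaged over all clusters, vanishes above six dimensions. We make no claim here about infinite variance trees or about $d\leq6$.

Section \ref{clus} collects the required properties of critical clusters. Section \ref{hit} contains the main step, an exponential bound for the hitting probabilities of the killed walk. It is proved by a finite-size criterion in the spirit of Simon \cite{Simon} and Lieb \cite{Lieb}, applied to a quantity that is maximised over all continuations of an intrinsic ball. The upper bounds are deduced in Section \ref{up}. In Section \ref{low} we prove the lower bounds by joining small clusters into a chain along which the walk can move quickly.

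\section{Percolation cluster properties}\label{clus}

Let $B(\ell):=\{y:d_\omega(0,y)\leq\ell\}$, let $\partial B(\ell)$ be the set of vertices at distance exactly $\ell$, which we call level $\ell$, and let $Z_\ell:=|\partial B(\ell)|$. The ball about another point $z$ is $B_z(\ell)$. Besides the Harris and BK inequalities \cite{Grimmett}, we use three published results, all valid under (\ref{T}). First, by \cite{HMS}, Theorem 1.1, percolation with parameter $p\leq p_c$ satisfies
\begin{equation}\label{hms}
\bP_p(0\lra x)\lesssim\jp{x}^{2-d}e^{-c(p_c-p)^{1/2}|x|}.
\end{equation}
Second, by \cite{KN09}, Theorem 1.3 and its proof, there is a constant $C_0\geq1$ such that percolation with parameter $p_c$ on \emph{any subgraph} of $\Zd$ satisfies
\begin{equation}\label{arm}
\bP(Z_\ell>0)\leq C_0\ell^{-1},\hspace{20pt}\forall\ell\in\mathbb{N}.
\end{equation}
Third, by \cite{KN11},
\begin{equation}\label{earm}
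\bP(0\lra y\mbox{ for some }|y|\geq R)\lesssim R^{-2}.
\end{equation}
We also note two elementary consequences of (\ref{T}):
\begin{equation}\label{conv}
\tau^{*j}(x)\lesssim\jp{x}^{2j-d}\hspace{10pt}(j=2,3),\hspace{20pt}\tau(a)\tau(b)\lesssim\tau(a+b)\left(\tau(a)+\tau(b)\right).
\end{equation}

\emph{All estimates in this section and the next are asserted for percolation with parameter $p_c$ on an arbitrary subgraph of $\Zd$, from an arbitrary base point, with uniform constants.} The function $\tau$ always refers to the full lattice.

This uniformity, which we take from \cite{NP} and \cite{KN09}, allows us to iterate. Let $\cF_j$ be generated by $B(j)$ and the states of all edges with an endpoint in $B(j-1)$. For $y\in\partial B(j)$, the \emph{forward graph} of $y$ is the subgraph of $\omega$ induced on $(\Zd\backslash B(j))\cup\{y\}$. Given $\cF_j$, it is percolation on a subgraph of $\Zd$. If an open path runs from $0$ to a vertex $t\notin B(j)$, then its last vertex $y$ in $B(j)$ belongs to $\partial B(j)$, and the rest of the path lies in the forward graph of $y$. The distance from $y$ to $t$ in that graph is at least $d_\omega(0,t)-j$.

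\begin{lem}\label{paths} For all $x\in\Zd$ and $\ell\in\mathbb{N}$, the following hold.\\
(a) $\bP(x\in B(\ell))\lesssim\jp{x}^{2-d}e^{-c|x|^2/\ell}$ and $\bE|B(\ell)|\lesssim\ell$.\\
(b) The probability that $0$ and $x$ are joined by an open self-avoiding path of length at least $\ell$ is at most $C\ell^{1-d/2}$.\\
(c) $\bE(|B(\ell)|^2)\lesssim\ell^3$ and, for $k=1,2$,
\[\bE\left(|B(\ell)|^k;x\in B(\ell)\right)\lesssim\ell^{2k-1}\jp{x}^{4-d}e^{-c|x|^2/\ell}.\]
\end{lem}
\begin{proof} By monotonicity we may work on $\Zd$. Write $\tau_\ell(x):=\bP(x\in B(\ell))$, which vanishes if $|x|>\ell$. Deleting each open edge with probability $\varepsilon$ shows that $(1-\varepsilon)^\ell\tau_\ell(x)\leq\bP_{(1-\varepsilon)p_c}(0\lra x)$. For $|x|\leq\ell$, apply (\ref{hms}) with $\varepsilon=\theta|x|^2/\ell^2$ and $\theta$ a small constant. This gives the first part of (a), and summing over $x$ gives the second.

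For (b) we may assume $\ell\geq2d$. Suppose there is a path as described with length in $[\ell,2\ell]$. Then there are at least $c\ell^{d-1}$ ways to cut it into $d$ edge-disjoint pieces, so by the Markov and BK inequalities this event has probability at most $C\ell^{1-d}\tau_{2\ell}^{*d}(x)$. With $q=d/(d-1)$, part (a) gives $\|\tau_{2\ell}\|_q\lesssim\ell^{1/2}$, and Young's inequality gives $\tau_{2\ell}^{*d}(x)\leq\|\tau_{2\ell}\|_q^d\lesssim\ell^{d/2}$. Summing over dyadic lengths proves (b).

For (c) we use the tree-graph argument of \cite{AN}. In a breadth-first spanning tree of $B(\ell)$, the paths from $0$ to any given vertices split into edge-disjoint segments of length at most $\ell$. The BK inequality therefore bounds the three expectations by constant multiples of
\[\|\tau_\ell\|_1^3,\hspace{20pt}\|\tau_\ell\|_1\tau_\ell^{*2}(x),\hspace{20pt}\|\tau_\ell\|_1^3\tau_\ell^{*2}(x)+\|\tau_\ell\|_1^2\tau_\ell^{*3}(x),\]
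respectively. In each convolution one increment has norm at least $|x|/3$. Hence (a) and (\ref{conv}) give $\tau_\ell^{*j}(x)\lesssim\jp{x}^{2j-d}e^{-c|x|^2/\ell}$ for $j=2,3$. Since $\jp{x}^2e^{-c|x|^2/\ell}\lesssim\ell$ for any fixed $c>0$, the result follows.
\end{proof}

The next lemma separates a ball from what happens beyond it.

\begin{lem}\label{avg} Let $F\geq0$ be $\cF_\ell$-measurable, and let $\mathcal{A}$ be an event such that $\bP(\mathcal{A}|\cF_j)\leq\theta Z_j$ for $\ell\leq j\leq2\ell$. Then
\[\bE(F;\mathcal{A})\leq\theta\ell^{-1}\bE\left(F|B(2\ell)|;Z_\ell>0\right)\lesssim\theta\left(\ell\,\bE(F^2;Z_\ell>0)\right)^{1/2}.\]
The hypothesis holds in the following cases:\\
(i) $\mathcal{A}=\{Z_L>0\}$ with $L\geq4\ell$, and $\theta=CL^{-1}$;\\
(ii) $\mathcal{A}=\{4\ell\leq d_\omega(0,x)<\infty\}$, and $\theta=C\ell^{1-d/2}$;\\
(iii) $\mathcal{A}=\{0\lra w\}$ with $|w|>4\ell$, and $\theta=C\tau(w)$.
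\end{lem}
\begin{proof} Average the inequality $\bE(F;\mathcal{A})\leq\theta\bE(FZ_j)$ over $j$, and then apply the Cauchy-Schwarz inequality and Lemma \ref{paths}(c). For the three cases, take a union bound over the forward graphs of the vertices in $\partial B(j)$, and use (\ref{arm}), Lemma \ref{paths}(b) and (\ref{T}) respectively.
\end{proof}

We next show that a long cluster is unlikely to be thin. The argument is that of Nachmias and Peres \cite{NP}.

\begin{lem}\label{thin} For integers $L\geq\rho\geq1$ and $\eta>0$,
\[\bP\left(Z_L>0,\ |B(\rho)|\leq\eta\rho^2\right)\lesssim L^{-1}e^{-c/\eta}.\]
\end{lem}
\begin{proof} The event is empty unless $\eta\rho\geq1$. In view of (\ref{arm}), we may therefore assume that $\rho\geq16$ and $\rho^{-1}\leq\eta\leq1$. Call level $j$ thin if $Z_j\leq h:=8\eta\rho$. On the event in question, fewer than $\rho/8$ of the levels $0,\dots,\rho$ fail to be thin. Let $m:=\lceil2C_0h\rceil$ and $J:=\lfloor\rho/(16m)\rfloor$. Let $j_0$ be the first thin level with $j_0\geq\rho/4$, and let $j_{i+1}$ be the first thin level with $j_{i+1}\geq j_i+m$. These are stopping times, and on our event $j_J\leq\rho/4+1+Jm+\rho/8\leq\rho/2$.

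By (\ref{arm}), the cluster reaches level $\lceil\rho/4\rceil$ with probability at most $C/\rho$. From each level $j_i$, it survives $m$ further levels with conditional probability at most $hC_0/m\leq1/2$. From level $j_J\leq\rho/2$, it reaches level $L$ with conditional probability at most $Ch/L$. The product of these bounds is at most $C\eta2^{-J}/L$, and $J\geq c/\eta-1$.
\end{proof}

We will study the walk through an electrical network; see \cite{LP} for background. Let $H$ be a finite connected subgraph of $\Zd$ with at least one edge, and let $\mu\in(0,1]$. Give each edge unit conductance, and join each vertex $y$ to a grounded cemetery by a conductance $\mu\deg(y)$. The effective resistance from $z$ to the cemetery, and the voltage at $y$ when $z$ is held at voltage one, are
\[R_\mu(z)=\sum_{m\geq0}(1+\mu)^{-m-1}p_m(z,z),\hspace{20pt}h_z(y)=E_y\left((1+\mu)^{-T_z}\right).\]
The total current is $R_\mu(z)^{-1}=\mu\sum_y\deg(y)h_z(y)$, and no edge carries more than this. The triangle inequality for resistance, together with Thomson's principle applied to a flow that spreads uniformly over $B_z(\rho)$ along geodesics, gives
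\begin{equation}\label{Rup}
R_\mu(y)\leq d_H(y,z)+R_\mu(z),\hspace{20pt}R_\mu(z)\leq\rho+\frac{1}{\mu|B_z(\rho)|}.
\end{equation}
In the other direction, Dirichlet's principle gives
\begin{equation}\label{Rlow}
R_{\rho^{-3}}(z)^{-1}\leq\cC_\rho(z):=R_{eff}(z,\partial B_z(\rho))^{-1}+2d\rho^{-3}|B_z(\rho)|.
\end{equation}
Here $R_{eff}$ is the resistance in $H$ without the cemetery, and the first term is zero if $\partial B_z(\rho)=\emptyset$. Note that $\cC_\rho(0)$ is $\cF_\rho$-measurable. We say that $z$ is \emph{$(\Lambda,\rho)$-regular} if $\cC_\rho(z)\leq\Lambda/\rho$ and $|B_z(\rho)|\geq\rho^2/\Lambda$.

\begin{lem}\label{reg} For $\rho\in\mathbb{N}$, we have $\bE(\cC_\rho(0))\lesssim\rho^{-2}$. Moreover, for $\Lambda\geq1$ and $|w|>4\rho$,
\[\bP\left(0\lra w,\ 0\mbox{ is not }(\Lambda,\rho)\mbox{-regular}\right)\lesssim\Lambda^{-1/2}\tau(w).\]
\end{lem}
\begin{proof} We count ``lanes'' as in \cite{NP} and \cite{KN09}. For $0\leq j<\rho/2$, let $Y_j$ be the set of $y\in\partial B(j)$ whose forward graph reaches distance $\rho/2$ from $y$. The open edges from $Y_j$ to level $j+1$ separate $0$ from $\partial B(\rho)$, and these cutsets are disjoint. The Nash-Williams and Cauchy-Schwarz inequalities give $R_{eff}(0,\partial B(\rho))^{-1}\lesssim\rho^{-2}\sum_j|Y_j|$. Since $\bE|Y_j|\lesssim\rho^{-1}\bE Z_j$ by (\ref{arm}), the first claim follows from Lemma \ref{paths}(a).

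By Markov's inequality and Lemma \ref{thin}, the probability that $Z_\rho>0$ and $0$ is not regular is at most $C/(\Lambda\rho)$. The second claim now follows from Lemma \ref{avg}(iii).
\end{proof}

\section{Hitting time estimates}\label{hit}

Fix $\rho\in\mathbb{N}$ and let $\mu:=\rho^{-3}$. We aim to show that $h_0$ decays exponentially on the scale $\rho$. Cycles make it awkward to factorise $h_0$ over successive annuli, because the walk can leave a ball at one point and re-enter it at another. We deal with this by taking the worst case over everything outside the ball.

For $L\in\mathbb{N}$, call a finite connected subgraph $H$ of $\Zd$ an \emph{extension} of $B(L)$ if it contains $0$ and agrees with $\omega$ on every edge with an endpoint in $B(L-1)$. Define
\[M_L:=\sup\left\{h_0^H(y):H\mbox{ is an extension of }B(L),\ y\in H,\ d_H(0,y)\geq L\right\},\]
with $M_L:=0$ if $Z_L=0$. Then $M_L\in[0,1]$ is $\cF_L$-measurable and non-increasing in $L$.

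\begin{propn}\label{decay} There is a constant $\rho_0$ such that, for all integers $\rho\geq\rho_0$ and $L\geq1$,
\[\bE(M_L)\lesssim L^{-1}e^{-cL/\rho}.\]
\end{propn}
\begin{proof} Let $a(L)$ be the supremum of $\bE(M_L)$ over all subgraphs of $\Zd$. This is non-increasing, and $a(L)\leq C_0/L$ by (\ref{arm}). We first reduce the problem to a single scale, by showing that
\begin{equation}\label{submult}
M_L\leq M_j\sum_{y\in\partial B(j)}M^y_{L-j},\hspace{20pt}1\leq j<L,
\end{equation}
where $M^y$ is defined like $M$, but in the forward graph of $y$ and with base point $y$.

Let $H$ be an extension of $B(L)$, and let $d_H(0,t)\geq L$. Decompose the walk from $t$ according to the point $y\in\partial B(j)$ at which it first enters $B(j)$. The part after this time contributes a factor $h_0^H(y)\leq M_j$. Until this time, the walk stays in the component $H_y$ of $y$ in the subgraph of $H$ obtained by deleting $B(j)\backslash\{y\}$. Degrees in $H_y$ are no larger than in $H$, so this part contributes at most $h_y^{H_y}(t)$, or zero if $t\notin H_y$. Finally, $H_y$ is an extension of the ball of radius $L-j$ about $y$ in its forward graph, and $d_{H_y}(y,t)\geq L-j$. Thus $h_y^{H_y}(t)\leq M^y_{L-j}$, which proves (\ref{submult}).

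For $L>2s$ and $s\leq j\leq2s$, conditioning on $\cF_j$ in (\ref{submult}) gives $\bE(M_L)\leq\bE(M_sZ_j)a(L-2s)$. Averaging over $j$ as in Lemma \ref{avg}, we obtain
\begin{equation}\label{fsc}
a(L)\leq C\left(s\,a(s)\right)^{1/2}a(L-2s).
\end{equation}
It is therefore enough to show that $s\,a(s)$ can be made arbitrarily small, uniformly in large $\rho$, by taking $s=K\rho$ with $K$ a large constant. Indeed, the factor in (\ref{fsc}) is then at most $1/2$, and iteration yields $a(L)\leq2^{-\lfloor L/(4s)\rfloor}a(\lceil L/2\rceil)$.

Fix $\delta\in(0,1)$, $\Lambda\geq1$ and an integer $K\geq4$, and suppose $\rho\geq2\Lambda/\delta$. By Lemmas \ref{avg}(i) and \ref{reg},
\begin{equation}\label{bad1}
\bP\left(\cC_\rho(0)>\Lambda/\rho,\ Z_s>0\right)\lesssim\Lambda^{-1/2}s^{-1}.
\end{equation}
Suppose now that $\cC_\rho(0)\leq\Lambda/\rho$ and $M_s>\delta$. Choose an extension $H$ of $B(s)$ in which $h:=h_0^H$ exceeds $\delta$ at some vertex at distance at least $s$ from $0$. By (\ref{Rlow}), the total current is at most $\Lambda/\rho$. Hence $h$ changes by at most $\Lambda/\rho$ across any edge, and the set $W:=\{h>\delta/2\}$ satisfies $|W|\leq2\Lambda\rho^2/\delta$.

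By the maximum principle, every component of $\{h>\delta\}$ contains $0$. So there is a self-avoiding path $\gamma$ from $0$ to level $s$ on which $h>\delta$. We stop $\gamma$ when it first reaches level $s$, so that it is open in $\omega$. For $0\leq j\leq s/2$, let $y_j$ be the last vertex of $\gamma$ in $B(j)$. The forward graph of $y_j$ reaches distance $s/2$ from $y_j$. Let $U_j$ be the ball of radius $\rho':=\lfloor\delta\rho/(2\Lambda)\rfloor$ about $y_j$ in this forward graph. Then $U_j\subseteq W$, and $U_j$ lies between levels $j$ and $j+\rho'$. Consequently
\[\sum_{0\leq j\leq s/2}|U_j|\leq(\rho'+1)|W|\leq\rho|W|.\]
It follows that at least $s/4$ indices $j$ satisfy $|U_j|\leq4|W|/K\leq\eta\rho'^2$, where $\eta:=C(\delta,\Lambda)/K$.

Let $\cN$ count the pairs $(j,y)$, with $j\leq s/2$ and $y\in\partial B(j)$, for which the forward graph of $y$ reaches distance $s/2$ and has at most $\eta\rho'^2$ vertices within distance $\rho'$ of $y$. We have just shown that $\cN\geq s/4$. On the other hand, Lemmas \ref{paths}(a) and \ref{thin} give $\bE\cN\lesssim e^{-c/\eta}$. Combining Markov's inequality with (\ref{arm}) and (\ref{bad1}), we conclude that
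\[s\,a(s)\lesssim\delta+\Lambda^{-1/2}+e^{-cK/C(\delta,\Lambda)},\]
where the implied constant does not depend on $\delta$, $\Lambda$ or $K$. Choosing $\delta$ small, $\Lambda$ large and then $K$ large completes the proof.
\end{proof}

Optimising over the killing rate converts this into a bound on hitting times. From now on we write $\xi=\xi(\ell,n):=(\ell^3/n)^{1/2}$.

\begin{cor}\label{hitting} For $\ell,n\in\mathbb{N}$, there is an $\cF_\ell$-measurable random variable $H_\ell\in[0,1]$ such that $\bE(H_\ell)\lesssim\ell^{-1}e^{-c\xi}$ and $P^\omega_y(T_0\leq2n)\leq H_\ell$ whenever $d_\omega(0,y)\geq\ell$.
\end{cor}
\begin{proof} If $\ell>2n$, take $H_\ell=0$. Otherwise let $\rho:=\lceil A(n/\ell)^{1/2}\rceil$, where $A\geq2\rho_0+2$ is a constant, and set $H_\ell:=\min\{1,(1+\rho^{-3})^{2n}M_\ell\}$. The cluster of the origin is itself an extension of $B(\ell)$, so $H_\ell$ bounds the hitting probability. By Proposition \ref{decay},
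\[\bE(H_\ell)\lesssim\ell^{-1}\exp\{2A^{-3}\xi-cA^{-1}\xi\},\]
with $c$ independent of $A$. It remains to take $A$ large.
\end{proof}

\section{Transition density upper bounds}\label{up}

We begin with a deterministic inequality that passes from hitting probabilities to the transition density at a fixed time. Throughout this section, $D:=d_\omega(0,x)$.

\begin{lem}\label{interp} If the cluster of $0$ is finite, has at least one edge and contains $x$, then
\[p_n(0,x)\lesssim n^{-1}\left(R_{1/n}(0)+D\right)P^\omega_x(T_0\leq2n)^{1/2},\hspace{20pt}\forall n\in\mathbb{N}.\]
\end{lem}
\begin{proof} Let $\theta:=(1+1/n)^{-1}$ and $R:=R_{1/n}(0)+D$. Let $\nu_y$ be the spectral measure on $[-1,1]$ with moments $p_m(y,y)$. The odd moments vanish, and so (\ref{Rup}) gives
\[\int(1-\theta^2t^2)^{-1}d\nu_y(t)=\theta^{-1}R_{1/n}(y)\leq2R,\hspace{20pt}y\in\{0,x\}.\]
By the spectral theorem and the Cauchy-Schwarz inequality, for any polynomial $\varphi(t)=\sum_m\varphi_mt^m$,
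\[\Big|\sum_m\varphi_mp_m(0,x)\Big|\leq2R\sup_{|t|\leq1}|\varphi(t)|(1-\theta^2t^2).\]
Apply this to $t^n$ and to $t^m(1-t^2)$, using $1-\theta^2t^2\leq1-t^2+2/n$. We obtain a constant $C_1$ such that
\[\lambda:=p_n(0,x)\leq C_1Rn^{-1},\hspace{20pt}|p_{m+2}(0,x)-p_m(0,x)|\leq C_1Rn^{-2},\hspace{10pt}\forall m\geq n.\]
Thus $p_{n+2i}(0,x)\geq\lambda/2$ for $0\leq i\leq\lambda n^2/(2C_1R)$, and all such $i$ are at most $n/2$. The strong Markov property now yields
\[\frac{\lambda^2n^2}{4C_1R}\leq\sum_{m\leq2n}p_m(x,0)\leq P^\omega_x(T_0\leq2n)\sum_{m\leq2n}p_m(0,0)\lesssim P^\omega_x(T_0\leq2n)R.\qedhere\]
\end{proof}

In both proofs below we split according to the events $\cD_\ell:=\{4\ell\leq D<8\ell\}$. The two costs described in the introduction are combined through the inequality
\begin{equation}\label{amgm}
|x|^2/\ell+\xi\geq(|x|^2/\ell)^{3/5}\xi^{2/5}=\Phi(x,n).
\end{equation}

\begin{proof}[Proof of the upper bound in Theorem \ref{free}] The bound is trivial for $|x|<4$. For other $x$, the events $\cD_\ell$ with $\ell\in\{1,2,4,\dots\}$ cover $\{0\lra x\}$. On $\cD_\ell$, Lemma \ref{interp}, Corollary \ref{hitting} and (\ref{Rup}) give
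\[p_n(0,x)\lesssim\ell^{-2}F,\hspace{20pt}F:=\left(\xi^2+\frac{\ell^2}{|B(\ell)|}\right)H_\ell^{1/2}.\]
Lemma \ref{thin} implies that $\bE((\ell^2/|B(\ell)|)^8;Z_\ell>0)\lesssim\ell^{-1}$. By the Cauchy-Schwarz inequality and Corollary \ref{hitting}, it follows that $\bE(F^4;Z_\ell>0)\lesssim\ell^{-1}e^{-c\xi}$. Applying Lemma \ref{avg}(ii) to $F^2$, we get
\[\bE(F^2;\cD_\ell)\lesssim\ell^{1-d/2}e^{-c\xi}.\]
We also have $\bP(\cD_\ell)\lesssim\ell^{1-d/2}e^{-c|x|^2/\ell}$, by Lemma \ref{paths}(a) when $|x|^2\geq\ell$ and by Lemma \ref{paths}(b) otherwise. Hence, by the Cauchy-Schwarz inequality and (\ref{amgm}),
\[\mathbb{P}(X_n=x)\lesssim\sum_\ell\ell^{-1-d/2}e^{-c|x|^2/\ell-c\xi}\lesssim e^{-c\Phi(x,n)}\sum_\ell\ell^{-1-d/2}e^{-c|x|^2/\ell}.\]
The last sum, which runs over dyadic $\ell$, is at most $C|x|^{-d-2}$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{iic}] Let $r:=\lceil n^{1/3}\rceil$. We claim that, for $\ell\in\{r,2r,4r,\dots\}$,
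\begin{equation}\label{dyad}
\mathbb{P}_\infty(X_n=x,\ \cD_\ell)\lesssim\ell n^{-1}\jp{x}^{4-d}e^{-c|x|^2/\ell-c\xi},
\end{equation}
and that the same bound holds with $\ell=r$ when $\cD_\ell$ is replaced by $\{D<4r\}$. Since $\ell n^{-1}=n^{-2/3}\xi^{2/3}$, the result then follows from (\ref{amgm}) by summing over $\ell$. The probability in (\ref{dyad}) depends on finitely many edges. It therefore suffices to bound it under $\bP(\cdot\,|\,0\lra w)$ for large $|w|$, where the cluster is finite.

Set $L:=8\ell$ and $V:=1+\ell^2/|B(4L)|$. Since $n\leq\ell^3$, Lemma \ref{interp}, Corollary \ref{hitting} and (\ref{Rup}) give
\[p_n(0,x)\mathbf{1}_{\cD_\ell}\lesssim\ell n^{-1}F,\hspace{20pt}F:=VH_\ell^{1/2}\mathbf{1}_{\cD_\ell}.\]
The variable $F$ is $\cF_{4L}$-measurable and vanishes unless $x\in B(L)$. By Lemma \ref{avg}(iii), the Cauchy-Schwarz inequality and Lemma \ref{paths}(c),
\begin{equation}\label{cs}
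\begin{split}
\bE(F\,|\,0\lra w)&\lesssim\ell^{-1}\bE\left(F|B(8L)|;Z_{4L}>0\right)\\
&\lesssim\left(\ell\,\bE(F^2;Z_{4L}>0)\right)^{1/2}\left(\jp{x}^{4-d}e^{-c|x|^2/\ell}\right)^{1/2}.
\end{split}
\end{equation}
We estimate the two factors of $F$ separately.

Suppose $Z_{4L}>0$ and $|B(4L)|\leq\eta L^2$, and let $L\leq j\leq2L$. Then some $y\in\partial B(j)$ has a forward graph that reaches distance $2L$ and has at most $\eta L^2$ vertices within that distance. By Lemma \ref{thin}, this event satisfies the hypothesis of Lemma \ref{avg} at scale $L$ with $\theta=CL^{-1}e^{-c/\eta}$. Together with Lemma \ref{paths}(c), this gives
\[\bP\left(D\leq L,\ Z_{4L}>0,\ |B(4L)|\leq\eta L^2\right)\lesssim\ell^{-1}\jp{x}^{4-d}e^{-c/\eta},\hspace{20pt}\forall\eta>0,\]
and hence
\begin{equation}\label{V4}
\bE\left(V^4;D\leq L,\ Z_{4L}>0\right)\lesssim\ell^{-1}\jp{x}^{4-d}.
\end{equation}
For the other factor, Lemma \ref{avg}(ii) and Corollary \ref{hitting} give
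\[\bE(H_\ell^2;\cD_\ell)\lesssim\ell^{1-d/2}e^{-c\xi}\lesssim\ell^{-1}\jp{x}^{4-d}(1+|x|^2/\ell)^de^{-c\xi}.\]
By the Cauchy-Schwarz inequality, $\ell\,\bE(F^2;Z_{4L}>0)\lesssim\jp{x}^{4-d}(1+|x|^2/\ell)^de^{-c\xi}$. Substituting into (\ref{cs}) proves (\ref{dyad}), as the polynomial factor is absorbed by the Gaussian one.

For the event $\{D<4r\}$, take $\ell=r$ and $F:=V\mathbf{1}_{\{D<4r\}}$. In this case $\xi\leq3$, so (\ref{cs}) and (\ref{V4}) suffice.
\end{proof}

\section{Transition density lower bounds}\label{low}

We will exhibit configurations in which $0$ is joined to $x$ by a chain of small clusters. The clusters are revealed one at a time, and each must avoid its predecessors. As in \cite{AN}, we control this by the triangle diagram, starting each new cluster a large fixed distance from the previous one and closing the gap by a local modification.

For a finite set $S$, let $C^S(v)$ be the cluster of $v$ after all edges touching $S$ are removed, and let $U_S(v):=\sum_{a\in S}\tau(v-a)$. If $v\lra t$ but $t\notin C^S(v)$, then $v\lra a$ and $a\lra t$ occur disjointly for some $a\in S$. By the BK inequality and (\ref{conv}), we can therefore fix $\eta\in(0,1)$ such that
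\begin{equation}\label{off}
U_S(v)\leq\eta\mbox{ and }U_S(t)\leq\eta\hspace{10pt}\Longrightarrow\hspace{10pt}\bP\left(t\in C^S(v)\right)\geq\tfrac12\tau(t-v).
\end{equation}
Throughout this section $L$ is a large integer and $s:=L^2$. For a constant $N\in\mathbb{N}$ to be chosen, we write $u:=Ne_1$ and $\eta':=\eta p_c^N/8$. Boxes are balls for the $\ell^\infty$ norm, and the intrinsic radius of $C^S(v)$ is measured from $v$. Our first lemma provides one step of the chain.

\begin{lem}\label{step} There are constants $N,K,c_1$ such that the following holds for each $\Theta<\infty$ and all $L\geq L_0(\Theta)$. Let $Q$ and $Q^+$ be boxes of radii $L$ and $2L$, with a common centre at distance between $3L$ and $7L$ from $v$. Suppose that $U_S(v)\leq\eta$ and $\sum_{t\in Q^+}U_S(t)\leq\Theta L^6$. Call $A:=C^S(v)$ small if it has at most $Ks^2$ vertices, has intrinsic radius at most $Ks$, and lies in the box of radius $KL$ about $v$. Call $t\in A\cap Q$ an exit if $A$ is small and
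\[U_A(t+u)\leq\eta/4,\hspace{20pt}U_S(t+u)\leq\eta'.\]
Then the number $\cN$ of exits satisfies $c_1s\leq\bE\cN\lesssim s$ and $\bE(\cN^2)\geq c_1s^3$.
\end{lem}
\begin{proof} Since $d>6$, for large $L$ at least half of the points $t\in Q$ satisfy $U_S(t)\leq\eta$ and $U_S(t+u)\leq\eta'$. By (\ref{off}), the expected number of such points in $A$ is at least $3c_2s$, where $c_2>0$ does not depend on $N$, $K$ or $\Theta$. We show that the two remaining requirements each remove at most $c_2s$ from this expectation. We use the bound
\[\sum_{t\in Q}\tau(t-b)\lesssim s(1+|b-v|/L)^{2-d},\hspace{20pt}\forall b\in\Zd,\]
which in particular gives $\bE\cN\lesssim s$.

By the tree-graph inequality \cite{AN},
\[\sum_{t\in Q}\bE\left(U_A(t+u);t\in A\right)\leq\sum_{z}\tau(z)\tau^{*2}(z+u)\sum_{t\in Q}\tau(t-z-v)\lesssim\tau^{*3}(u)s\lesssim N^{6-d}s.\]
By Markov's inequality, the first requirement is handled by taking $N$ large.

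Similarly,
\[\bE(|A\cap Q|^2)\leq\sum_b\tau(v-b)\Big(\sum_{t\in Q}\tau(t-b)\Big)^2\lesssim s^3.\]
Apply (\ref{arm}) and Lemma \ref{paths}(a) at radius $\lfloor K^{1/2}s\rfloor$, together with (\ref{earm}). This shows that $A$ fails to be small with probability at most $CK^{-1/2}s^{-1}$. Hence $\bE(|A\cap Q|;A\mbox{ not small})\lesssim K^{-1/4}s$, and the second requirement is handled by taking $K$ large.

Finally, (\ref{earm}) gives $\bP(\cN>0)\lesssim s^{-1}$, so $\bE(\cN^2)\geq(\bE\cN)^2/\bP(\cN>0)\gtrsim s^3$.
\end{proof}

With $N$ and $K$ now fixed, we turn to the last step of the chain, which must contain a prescribed point.

\begin{lem}\label{last} There are constants $K'\geq K$ and $N'$ such that the following holds for large $L$. Suppose that $L\leq|v-x|\leq(K+17)L$ and $U_S(v),U_S(x)\leq\eta$. Let $v'$ satisfy $|v'-v|\geq N'$ and $|v'-x|\geq L$. Then, with probability at least $cs^{1-d/2}$, the cluster $A:=C^S(v)$ contains $x$, has at most $K's^2$ vertices, has intrinsic radius at most $K's$, and satisfies $U_A(v')\leq\eta'$.
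\end{lem}
\begin{proof} By (\ref{off}), $\bP(x\in A)\gtrsim s^{1-d/2}$. Let $D$ be the distance from $v$ to $x$ in $A$, and centre balls at $v$. For integers $K_1\geq1$, $K_2\geq4$ and $K_3\geq1$, put $\ell:=K_1s$. Lemmas \ref{paths} and \ref{avg}(i) give
\begin{align*}
\bP(\ell<D<\infty)&\lesssim K_1^{1-d/2}s^{1-d/2},\\
\bP(D\leq\ell,\ Z_{K_2\ell}>0)&\lesssim(K_2\ell)^{-1}|v-x|^{4-d}\lesssim K_2^{-1}s^{1-d/2},\\
\bP(D\leq\ell,\ |B(K_2\ell)|>K_3s^2)&\lesssim K_1K_2K_3^{-1}s^{1-d/2}.
\end{align*}
Also, by the tree-graph inequality and (\ref{conv}),
\[\bE(U_A(v');x\in A)\leq\sum_b\tau(v-b)\tau(b-x)\tau^{*2}(b-v')\lesssim\tau(v-x)\left(N'^{\,6-d}+L^{6-d}\right).\]
Choose $K_1$, $K_2$, $K_3$ and $N'$ large, in this order. For large $L$, the four exceptional events then have total probability at most $\frac12\bP(x\in A)$.
\end{proof}

We also need a standard type of on-diagonal lower bound; compare \cite{BJKS}.

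\begin{lem}\label{diag} Let $\Lambda,\rho\in\mathbb{N}$ and $A_*:=63\Lambda^2$. Suppose a vertex $y$ of a finite connected subgraph of $\Zd$ satisfies $R_{\rho^{-3}}(y)\leq3\Lambda\rho$ and $R_{(A_*\rho)^{-3}}(y)\geq A_*\rho/(3\Lambda)$. Then $p_{2m}(y,y)\geq A_*^{-3}\rho^{-2}$ whenever $2m\leq\rho^3$.
\end{lem}
\begin{proof} The first hypothesis gives $\sum_{i\leq\rho^3}p_i(y,y)\leq2e\cdot3\Lambda\rho\leq18\Lambda\rho$. The second says that the series defining $R_{(A_*\rho)^{-3}}(y)$ is at least $21\Lambda\rho$, so its terms with $i>\rho^3$ sum to at least $\rho$. Since $p_i(y,y)$ vanishes for odd $i$ and is non-increasing along even $i$, these terms sum to at most $(A_*\rho)^3p_{2m}(y,y)$.
\end{proof}

The next proposition contains the construction.

\begin{propn}\label{chain} There are constants $L_0,C_1,c_*$ such that the following holds. Let $(x,n)$ be admissible, let $L\geq L_0$, and suppose that $|x|\geq(K+15)L$ and $n\geq C_1|x|L^5$. Then
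\[\mathbb{P}(X_n=x)\geq c_*^{|x|/L}L^{-d-2},\hspace{20pt}\mathbb{P}_\infty(X_n=x)\geq c_*^{|x|/L}L^{4-d}n^{-2/3}.\]
\end{propn}
\begin{proof} Let $k\geq1$ be the largest integer with $5kL\leq|x|-(K+10)L$. For $0\leq i\leq k$, let $Q_i$ be the box of radius $L$ centred at a lattice point nearest to $5iLx/|x|$.

\smallskip\noindent\emph{Step 1: revealing the clusters.} We reveal distinct clusters $A_0,\dots,A_k$ of $\omega$. The set revealed before $A_i$ will be denoted $S_i$. It is always a union of clusters, so the conditional law of the cluster of a vertex $v\notin S_i$ is that of $C^{S_i}(v)$. Begin with $S_0:=\emptyset$ and $v_0:=0$, let $A_0$ be the cluster of $0$, and put $S_1:=A_0$.

For $1\leq i\leq k$, choose an exit $t_i\in Q_i$ of $A_{i-1}$, in the sense of Lemma \ref{step} with $S=S_{i-1}$. Put $v_i:=t_i+u$. We will check below that
\begin{equation}\label{inv}
U_{S_i}(v_i)\leq\eta/2,\hspace{20pt}U_{S_i\backslash A_{i-1}}(v_i)\leq2\eta'.
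\end{equation}
Every point $a$ of the segment from $t_i$ to $v_i$ has $\tau(a-v_i)\geq p_c^N$. By (\ref{inv}), this segment therefore meets $S_i$ only in $A_{i-1}$, and $v_i\notin S_i$. Let $A_i$ be the cluster of $v_i$. Define the \emph{link} $J_i$ to be the part of the segment that runs from its last vertex in $A_{i-1}$ to the next vertex in $A_i$. We require that all interior vertices of $J_i$ are isolated in $\omega$, which has conditional probability at least $(1-p_c)^{2dN}$. We then set $S_{i+1}:=S_i\cup A_i\cup J_i$.

To verify (\ref{inv}), note that it holds for $i=1$ by the definition of an exit. For $i>1$, the only further contribution comes from the interior of $J_{i-1}$, and this is at most $CNL^{2-d}\leq\eta'$.

For $j<k$, the cluster $A_j$ is small. Together with its link, it has at most $Ks^2+N$ vertices, and lies within $(K+2)L$ of the centre of $Q_j$. Summing (\ref{T}) over these sets gives
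\[\sum_{t\in Q_{i+1}^+}U_{S_i}(t)\leq\Theta L^6\hspace{10pt}(i<k),\hspace{20pt}U_{S_k}(x)\lesssim L^{6-d},\]
with constants that do not depend on $k$. So, for large $L$, Lemma \ref{step} applies to $A_0,\dots,A_{k-1}$, and Lemma \ref{last} applies to $A_k$. We require $A_k$ to contain $x$ and to satisfy the volume and radius bounds of Lemma \ref{last}. Let $\Omega_{\mathbf{t}}$ be the event that all of these requirements are met for a given sequence $\mathbf{t}=(t_1,\dots,t_k)$. Successive conditioning gives
\begin{equation}\label{count1}
\sum_{\mathbf{t}}\bP(\Omega_{\mathbf{t}})\geq c^ks^k\cdot s^{1-d/2}.
\end{equation}

For the incipient infinite cluster we add a branch to a distant point $w$. Choose a second exit $t'$ of $A_{k-1}$ with $|t'-t_k|\geq N'$, and put $v':=t'+u$. By Lemma \ref{step}, the expected number of pairs $(t_k,t')$ is at least $c_1s^3-Cs\gtrsim s^3$. We require in addition that $U_{A_k}(v')\leq\eta'$, as Lemma \ref{last} permits. After increasing $N'$ if necessary, the interior of $J_k$ contributes at most $\eta'$ to $U_{S_{k+1}}(v')$. Hence
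\[U_{S_{k+1}}(v')\leq\eta,\hspace{20pt}U_{S_{k+1}\backslash A_{k-1}}(v')<p_c^N.\]
By (\ref{off}), for large $|w|$ the cluster $A'$ of $v'$ contains $w$ with conditional probability at least $c\tau(w)$. Define a link $J'$ from $A_{k-1}$ to a vertex $z\in A'$ as before, and require its interior vertices to be isolated.

Apply Lemma \ref{reg}, in the lattice with $S_{k+1}$ removed, at each of the at most $N+1$ possible positions of $z$. It shows that we can fix an integer $\Lambda\geq d$ with the following property: for any three given scales and all large $|w|$, we may also require $z$ to be $(\Lambda,\cdot)$-regular in $A'$ at those scales, while keeping the conditional probability above $c\tau(w)$. With $\Delta:=3K's$, the scales we use are
\[\rho_1:=C_2s,\hspace{20pt}\rho:=\lceil n^{1/3}\rceil+3(k+1)\Delta,\hspace{20pt}A_*\rho,\]
where $C_2$ is a large integer chosen in Step 3. Writing $\Omega^w_{\mathbf{t},t'}$ for the resulting event, we have
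\begin{equation}\label{count2}
\sum_{\mathbf{t},t'}\bP(\Omega^w_{\mathbf{t},t'})\geq c^ks^{k-1}\cdot s^3\cdot s^{1-d/2}\cdot\tau(w).
\end{equation}

\smallskip\noindent\emph{Step 2: opening the links.} On these events, every edge of every link is closed. Open them all. In the new configuration, the cluster of $0$ consists exactly of $A_0,\dots,A_k$ and their links, together with $J'$ and $A'$ in the second construction. Every edge of a link is a cut edge. For fixed exits and links, this operation multiplies probabilities by at least $p_c^N$ per link.

We bound the number of choices of exits and links that can lead to a given configuration. Fix a geodesic from $0$ to $x$ in that configuration. The initial vertices of $J_1,\dots,J_k$ lie on it in order, and each is within $\Delta$ steps of the previous one (or of $0$, for $J_1$). Likewise, the initial vertex of $J'$ lies on a fixed geodesic from $0$ to $w$, within $\Delta$ steps of that of $J_{k-1}$ (or of $0$, if $k=1$). Given its initial vertex, there are at most $(N+1)^2$ possibilities for a link and its exit. So there are at most $Cs$ choices per link.

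Let $\Gamma$ and $\Gamma^w$ be the sets of configurations produced by the two constructions, which have $k$ and $k+1$ links respectively. By (\ref{count1}) and (\ref{count2}),
\begin{equation}\label{gam}
\bP(\Gamma)\geq c^ks^{1-d/2},\hspace{20pt}\bP(\Gamma^w\,|\,0\lra w)\geq c^ks^{2-d/2}.
\end{equation}

\smallskip\noindent\emph{Step 3: crossing the chain.} Take a configuration in $\Gamma$ or $\Gamma^w$. Let $\mu:=\rho_1^{-3}$, and let $f:=h_x$ be the voltage in the network with killing rate $\mu$. Put $b_{-1}:=0$ and $b_k:=x$, and for $0\leq i<k$ let $b_i$ be the initial vertex of $J_{i+1}$. Let $G_i$ consist of $A_0,\dots,A_i$ and the links between them, together with $J'$ and $A'$ if these are present and $i\geq k-1$. Write
\[f_i:=f(b_i),\hspace{20pt}I_i:=\mu\sum_{y\in G_i}\deg(y)f(y),\hspace{20pt}I_{-1}:=0.\]
Current enters $G_i$ only at $b_i$. Therefore $f\leq f_i$ on $G_i$, and no edge of $G_i$ carries a current larger than $I_i$. The vertices $b_{i-1}$ and $b_i$ are within distance $\Delta$ in $G_i$. The branch $A'$ is attached only at $z$, so by Dirichlet's principle, as in (\ref{Rlow}), it draws a current of at most $f(z)\Lambda/\rho_1$. It follows that
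\[f_i\leq f_{i-1}+\Delta I_i,\hspace{20pt}I_i\leq I_{i-1}+\kappa f_i,\hspace{20pt}\kappa:=2d\mu(K's^2+2N)+\Lambda/\rho_1.\]
Choose $C_2$ so that $\kappa\Delta\leq1/2$. Then $Y_i:=f_i+\Delta I_i$ satisfies $f_i\leq2Y_{i-1}$ and $\Delta I_i\leq2Y_{i-1}$, so that $Y_i\leq4Y_{i-1}$. Since $f_k=1$ and $Y_{-1}=f(0)$, we obtain
\[4^{-k-1}\leq f(0)\leq P^\omega_0(T_x\leq n)+2^{-\mu n}.\]
Take $C_1:=C_2^3$. Then $\mu n\geq|x|/L\geq5k\geq2k+3$, and so $P^\omega_0(T_x\leq n)\geq4^{-k-2}$. As $n-T_x$ is even, the strong Markov property gives
\begin{equation}\label{sm}
P^\omega_0(X_n=x)\geq4^{-k-2}\min_{2m\leq n}p_{2m}(x,x).
\end{equation}

\smallskip\noindent\emph{Step 4: returning to $x$.} On $\Gamma$, the cluster has at most $Cks^2$ vertices, so $p_{2m}(x,x)\gtrsim(ks^2)^{-1}$ for all $m$. With (\ref{gam}) and (\ref{sm}), this proves the first bound.

On $\Gamma^w$, we have $d_\omega(x,z)\leq\rho$, and the cluster has at most $\rho^2$ vertices outside $A'$. Regularity of $z$ at scale $\rho$ and (\ref{Rup}) give $R_{\rho^{-3}}(x)\leq3\Lambda\rho$. Next, take the test function on $A'$ that gives (\ref{Rlow}) at scale $A_*\rho$, and extend it by the value one to the rest of the cluster. This shows that
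\[R_{(A_*\rho)^{-3}}(x)^{-1}\leq\frac{\Lambda}{A_*\rho}+\frac{2d\rho^2}{(A_*\rho)^3}\leq\frac{3\Lambda}{A_*\rho}.\]
Since $n\geq s^3$, we have $\rho\lesssim kn^{1/3}$. Lemma \ref{diag} therefore gives $p_{2m}(x,x)\gtrsim k^{-2}n^{-2/3}$ for $2m\leq n$. Combining this with (\ref{gam}) and (\ref{sm}), and letting $|w|\rightarrow\infty$, proves the second bound.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems \ref{iic} and \ref{free}] For $x\neq0$, set
\[L:=\left\lfloor\min\left\{\frac{|x|}{K+15},\left(\frac{n}{C_1|x|}\right)^{1/5}\right\}\right\rfloor.\]
If $L\geq L_0$, then $L\leq|x|$ and $|x|/L\lesssim1+\Phi(x,n)$, so Proposition \ref{chain} gives both bounds. In all remaining cases, either $n\leq C|x|$ or $|x|\leq C$. Fix a lattice path $\gamma$ of length $|x|_1$ from $0$ to $x$. By the Harris inequality, $\gamma$ is open with probability at least $p_c^{|x|_1}$ under $\bP$ and under each measure $\bP(\cdot\,|\,0\lra w)$.

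If $n\leq C|x|$, then $\Phi(x,n)\gtrsim n$. When $\gamma$ is open, the walk follows $\gamma$ and then oscillates on its last edge until time $n$ with probability at least $(2d)^{-n}$. Both annealed probabilities are thus at least $(p_c/2d)^n$, which is sufficient.

Suppose finally that $|x|\leq C$. With $\bP$-probability at least $c$, the cluster of $0$ is exactly $\gamma$, and in that case $P_0^\omega(X_n=x)\geq c$. This gives the lower bound in Theorem \ref{free}. For Theorem \ref{iic}, let $\rho:=\lceil n^{1/3}\rceil$. By Lemma \ref{reg}, there is a constant $\Lambda$ such that, for large $|w|$, the following has $\bP(\cdot\,|\,0\lra w)$-probability at least $c$: the path $\gamma$ is open, and $0$ is both $(\Lambda,\rho)$-regular and $(\Lambda,A_*\rho)$-regular. On this event, (\ref{Rup}), (\ref{Rlow}) and Lemma \ref{diag} show that the walk is at $0$ at time $n-|x|_1$ with probability at least $cn^{-2/3}$. It then follows $\gamma$ with probability at least $c$.
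\end{proof}

\begin{proof}[Proof of Corollary \ref{mom}] The estimate for $\bE_\infty(p_{2n}(0,0))$ is the case $x=0$ of Theorem \ref{iic}. The estimates for $\mathbb{E}_\infty(|X_n|^q)$ and $\mathbb{E}(|X_n|^2)$ follow by summing Theorems \ref{iic} and \ref{free} over $x$.

For the intrinsic distance, summing (\ref{dyad}) over $x$ gives
\[\mathbb{P}_\infty\left(4\ell\leq d_\omega(0,X_n)<8\ell\right)\lesssim\xi^2e^{-c\xi},\hspace{20pt}\ell\in\{r,2r,4r,\dots\},\]
which yields the upper bound for every $q$. For the lower bound, Lemmas \ref{avg}(iii) and \ref{paths}(c) give $\bE_\infty|B(\ell)|\lesssim\ell^2$. Two applications of the Cauchy-Schwarz inequality then give
\[\mathbb{P}_\infty\left(d_\omega(0,X_n)\leq\ell\right)\lesssim\left(\bE_\infty|B(\ell)|\;\bE_\infty(p_{2n}(0,0))\right)^{1/2}\lesssim\ell n^{-1/3}.\]
Taking $\ell$ to be a small multiple of $n^{1/3}$ proves the claim for large $n$. For the finitely many remaining $n$, the expectation is positive by Theorem \ref{iic}.
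\end{proof}

\end{document}
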